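\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\I}{\mathrm i}
\newcommand{\E}{\mathrm e}
\newcommand{\D}{\mathrm d}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\bL}{\mathbf L}
\newcommand{\X}{\langle X\rangle}
\newcommand{\ua}{u_{\rm a}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Blow-up in non-elliptic NLS]{Finite-time blow-up of modulated pulses in non-elliptic nonlinear Schr\"odinger equations}
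\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider nonlinear Schr\"odinger equations on $\R^d$ whose dispersion has indefinite signature, and construct smooth, decaying solutions which blow up in finite time. The solutions are slow modulations of a self-similar profile in fewer variables. They are obtained from a two-scale expansion over a system of modes which is closed to every order. The result covers the three-dimensional equation with normal dispersion for all powers slightly above the cubic one, and the cubic equation with three focusing directions in every dimension $d\ge4$. The cubic equations on $\R^2$ and $\R^3$ are not covered.
\end{abstract}

\maketitle

\section{Introduction and main result}

This paper concerns the formation of singularities for the nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
\I\partial_tu+\Box u+|u|^{p-1}u=0,\qquad \Box:=\Delta_x+\sum_{l=1}^m\epsilon_l\,\partial_{z_l}^2 .
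\end{equation}
Here $X=(x,z)\in\R^k\times\R^m$ with $k,m\ge1$, $d=k+m$, and $\epsilon_l=\pm1$. The equation is called \emph{non-elliptic}, or hyperbolic, if some $\epsilon_l$ equals $-1$. The main example is
\begin{equation}\label{optics}
\I\partial_tu+\partial_{x_1}^2u+\partial_{x_2}^2u-\partial_z^2u+|u|^{p-1}u=0\quad\text{on }\R^3,
\end{equation}
which models a laser pulse in a medium with \emph{normal dispersion}; the Kerr law corresponds to $p=3$.

The local theory is the same as in the elliptic case \cite{GS1}. For large data, however, the energy is indefinite, so it neither bounds the solution nor forces blow-up through the virial identity. There are no localized travelling waves \cite{GS2}, and asymptotic and numerical studies indicate that normal dispersion splits a focusing pulse, cf.\ \cite{FMP,Fi}. Whether a smooth localized solution of a non-elliptic NLS can blow up in finite time is a question going back to \cite{GS1}; see \cite{SuSu,SW} for surveys. Symmetry reductions produce singular solutions \cite{KNZ,CF}, but these are constant along non-compact sets and have infinite mass. To our knowledge no example with data in $H^\infty(\R^d)$ was known, for any dimension and any power.

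We answer the question affirmatively. Let $U(-t,x)$ be a radial self-similar blow-up solution, of finite energy, of the focusing NLS on $\R^k$. We shall show that, whatever the signs $\epsilon_l$, equation \eqref{nls} has a solution $u\in C([-T,0);H^\infty(\R^d))$ which is singular only at $(t,X)=(0,0)$ and satisfies there
\begin{equation}\label{approxintro}
u(t,x,z)\sim U\big(|z|^{2n}-t,\,x\big).
\end{equation}
The integer $n\ge2$ is arbitrary, and $\|\nabla u(t)\|_{L^2}\to\infty$ if $n$ is large. The precise statement is Theorem \ref{th1}. Together with the profiles constructed in \cite{BMR,DS}, it gives blow-up
\begin{itemize}
\item for \eqref{optics} and all $p>3$ close enough to $3$;
\item for the cubic equation with $k=3$, in every dimension $d\ge4$;
\item for every non-elliptic signature in every dimension $d\ge2$, either sign of the nonlinearity, and all $p>5$ close enough to $5$.
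\end{itemize}
The argument does not reach $p=3$ in \eqref{optics}, see Section \ref{cases}.

The method resembles the work of Giannoulis, Mielke and Sparber \cite{GMS} on modulated Bloch waves. They expand the solution in slow modulations of fast modes, require the mode system to be closed under the nonlinearity up to high order, and enlarge it when a resonance obstructs solvability. A small residual and Gronwall's lemma then justify the expansion. In \eqref{approxintro} the fast scale is $|x|\sim|t|^{1/2}$ and the slow one is $|z|\sim|t|^{1/(2n)}$. The modes are homogeneous functions of space and time, and resonances are resolved by adding logarithms. The resulting system is closed to every order, so the residual vanishes faster than any power of $|t|$. This outweighs the instabilities of the non-elliptic equation, which can amplify an error only by a power of $|t|$.

Several ideas come from earlier work. A collapse time which depends on $z$ appears in the formal modulation theory of \cite{FMP}. Anisotropic blow-up built on a lower-dimensional self-similar profile was constructed for the semilinear heat equation in \cite{MRS}. Delaying an ODE blow-up by a high power of the space variable is used in \cite{CMZ} for a non-conservative Schr\"odinger equation. Integrating backwards from the blow-up time goes back to \cite{Me}, and the treatment of non-integer powers through solutions without zeros to \cite{CN}. For blow-up without a virial argument in the defocusing elliptic case, see \cite{MRRS,BCGS}.

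Section \ref{secmode} introduces the profiles and the mode system, and proves the solvability lemma. Section \ref{formal} contains the formal expansion. In Section \ref{just} we sum it, prove stability and obtain the main theorem. Section \ref{cases} lists the equations covered. Appendix \ref{app} supplies the regularity of the profiles.

\section{Profiles, modes and resonances}\label{secmode}

We write $f(u)=|u|^{p-1}u$ and assume throughout that $p>1$ and
\[
\alpha:=\frac2{p-1},\qquad s:=\frac k2-\alpha\in(0,1).
\]

\subsection{The profile equation}

\begin{definition}\label{defprofile}
A \emph{profile} is a radial function $Q\in C^2(\R^k)$, $Q\not\equiv0$, with $\nabla Q\in L^2$ and $Q\in L^{p+1}$, which for some $\omega\in\R$ solves
\begin{equation}\label{profile}
\Delta Q+\tfrac{\I}2\big(y\cdot\nabla Q+\beta Q\big)+f(Q)=0,\qquad\beta:=\alpha+2\I\omega .
\end{equation}
\end{definition}

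For $k=1$, radial means even. Equation \eqref{profile} says that
\begin{equation}\label{U}
U(\sigma,x):=\sigma^{-\beta/2}Q(x/\sqrt\sigma)\quad\text{solves}\quad-\I\partial_\sigma U+\Delta_xU+f(U)=0
\end{equation}
for $\sigma>0$. We use the following existence results.

\begin{theorem}\label{known}
{\rm(i) (Bahri, Martel and Rapha\"el \cite{BMR})} For each $k\ge1$ there is $\eta_k>0$ such that a profile exists whenever $1+\frac4k<p<1+\frac4k+\eta_k$.

{\rm(ii) (Donninger and Sch\"orkhuber \cite{DS})} A profile exists for $k=3$, $p=3$.
\end{theorem}

These papers write the equation as $\Delta\Psi-\Psi+\I b(\alpha\Psi+y\cdot\nabla\Psi)+f(\Psi)=0$ with $b>0$. Setting $Q(y)=(2b)^{-\alpha/2}\Psi(y/\sqrt{2b})$ gives \eqref{profile} with $\omega=1/(2b)$. The proof of (ii) is computer-assisted.

Fix a profile and put
\[
\Omega:=\big([0,\infty)\times\R^k\big)\setminus\{(0,0)\},\qquad\varrho:=(\sigma+|x|^2)^{1/2}.
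\]
The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lemU}
The function $U$ extends to a smooth function without zeros on $\Omega$.
\end{lemma}

\subsection{The closed mode system}

\begin{definition}
For $\mu\in\C$, let $\cH^\mu$ be the space of smooth functions $w:\Omega\to\C$ which are radial in $x$ and satisfy $w(\lambda^2\sigma,\lambda x)=\lambda^\mu w(\sigma,x)$ for all $\lambda>0$. For real $\mu$, a \emph{mode of degree $\mu$} is a function $(\log\varrho)^jw$ with $w\in\cH^\mu$ and an integer $j\ge0$. We write $\cA^\mu$ for the linear span of the modes of degree $\mu$.
\end{definition}

This system is closed under the operations which we need. Each $\cA^\mu$ is invariant under conjugation, and for $w\in\cA^\mu$, $w'\in\cA^{\mu'}$ we have
\[
ww'\in\cA^{\mu+\mu'},\qquad\partial_\sigma w,\ \Delta_xw\in\cA^{\mu-2},\qquad\nabla_xw\cdot\nabla_xw'\in\cA^{\mu+\mu'-2}.
\]
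Since $\Omega$ is contractible, Lemma \ref{lemU} provides a smooth logarithm
\[
\Phi_0:=\log U\in-\beta\log\varrho+\cH^0\subset\cA^0 .
\]
Moreover $|U|^{p-1}\in\cH^{-2}$ and $|U|\asymp\varrho^{-\alpha}$. Linearizing \eqref{U} with respect to $\log U$ gives the real-linear operator
\begin{equation}\label{L}
\cL w:=-\I\partial_\sigma w+\Delta_xw+2\nabla_x\Phi_0\cdot\nabla_xw+(p-1)|U|^{p-1}\re w .
\end{equation}
We call a degree $\mu$ \emph{resonant} if $\cL$ has a nontrivial kernel in $\cH^\mu$. The mode system is closed under inversion of $\cL$ as well, whether or not the degree is resonant.

\begin{lemma}\label{solve}
For every $\mu_0\in\R$, the operator $\cL:\cA^{\mu_0}\to\cA^{\mu_0-2}$ is onto.
\end{lemma}

\begin{proof}
For $W=(w_1,w_2)$ consider the complex-linear operator
\[
\bL W:=-\I J\partial_\sigma W+\Delta_xW+2\diag(\nabla_x\Phi_0,\nabla_x\overline{\Phi_0})\cdot\nabla_xW+\tfrac{p-1}2|U|^{p-1}\begin{pmatrix}1&1\\1&1\end{pmatrix}W,
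\]
where $J=\diag(1,-1)$. If $\bL W=(F,\overline F)$, then $w=\frac12(w_1+\overline{w_2})$ solves $\cL w=F$. It therefore suffices to solve $\bL W=(\log\varrho)^jH$ in $(\cA^{\mu_0})^2$, for given $H\in(\cH^{\mu_0-2})^2$ and $j\ge0$.

To do so, we first solve
\begin{equation}\label{family}
\bL W=\varrho^{\mu-\mu_0}H,\qquad W\in(\cH^\mu)^2,
\end{equation}
with a complex parameter $\mu$. In terms of $W=\sigma^{\mu/2}G(r)$, $r=|x|/\sqrt\sigma$, this is a system of ordinary differential equations
\begin{equation}\label{ode}
G''+\tfrac{\I}2J(rG'-\mu G)+b(r)G'+c(r)G=h(r).
\end{equation}
By Lemma \ref{lemU} and homogeneity, the matrices $b$ and $c$ are $O(1/r)$ for $r\ge1$, and all their derivatives are bounded there.

\emph{Step 1: rapidly decreasing sources.} Let $\mu$ range over a disc. For large $r$, the quantities
\[
G_1:=G-\frac{2\I}rJG',\qquad G_2:=G'-\frac\mu rG
\]
determine $(G,G')$, with equivalent norms. If $h=0$, they satisfy
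\[
G_1'=O(r^{-1})(|G_1|+|G_2|),\qquad G_2'=-\tfrac{\I r}2JG_2+O(r^{-1})(|G_1|+|G_2|).
\]
The matrix $\I J$ is skew-Hermitian. Hence the propagator of \eqref{ode} from $r'\ge1$ to $r\ge1$ is bounded by $C(r/r'+r'/r)^C$.

Suppose that $h$ and all its derivatives decrease rapidly as $r\to\infty$. Then Duhamel's formula, integrated from infinity, gives a solution of \eqref{ode} with the same property. By the bound on the propagator it is the only such solution. It is holomorphic in $\mu$ if $h$ is. Note that $G$ decreases rapidly with all derivatives if and only if $W$ is smooth up to $\sigma=0$, $x\ne0$, and vanishes there to infinite order.

\emph{Step 2: exterior solutions.} Given $e\in\C^2$, we solve \eqref{family} on $\{\sigma\ge0,\ x\neq0\}$ with $W(0,x)=|x|^\mu e$. The coefficient of $\partial_\sigma$ in $\bL$ is invertible, and the other coefficients are smooth up to $\sigma=0$. So the equation determines recursively a formal series
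\[
|x|^\mu\sum_{\nu\ge0}c_\nu(\mu)\big(\sigma/|x|^2\big)^\nu,\qquad c_0=e,
\]
with entire coefficients $c_\nu$. Apply Borel's lemma in the variable $\sigma/|x|^2$, using the same cut-offs for all $\mu$ in the disc. We obtain a homogeneous function, holomorphic in $\mu$, which solves \eqref{family} up to an error vanishing to infinite order at $\sigma=0$. Step 1 removes this error for $r\ge1$, and \eqref{ode} continues the solution to all $r>0$.

Two exterior solutions with the same $e$ have the same Taylor series at $\sigma=0$, so they coincide by Step 1. The exterior solution is therefore entire in $\mu$. It is affine in $e$.

\emph{Step 3: matching.} Given $e'\in\C^2$, equation \eqref{ode} has a unique solution which is a smooth radial function on $\R^k$ and satisfies $G(0)=e'$. It is obtained from the usual Volterra equation at $r=0$, is entire in $\mu$, and is affine in $e'$. It agrees with the exterior solution if and only if the values and the first derivatives agree at $r=1$. This is a linear system of four equations for $(e,e')\in\C^4$. Its determinant $\mathcal D(\mu)$ is entire and does not depend on $H$.

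\emph{Step 4: $\mathcal D\not\equiv0$.} Let $\mu<\alpha-k/2$ be real with $\mathcal D(\mu)=0$. Then $\bL W=0$ for some nonzero $W\in(\cH^\mu)^2$. Both $w_1+\overline{w_2}$ and $\I(w_1-\overline{w_2})$ lie in the kernel of $\cL$, and one of them, say $w$, is nonzero. The function $\varphi=Uw$ solves
\[
-\I\partial_\sigma\varphi+\Delta_x\varphi+\tfrac{p+1}2|U|^{p-1}\varphi+\tfrac{p-1}2|U|^{p-3}U^2\overline\varphi=0 .
\]
Our restriction on $\mu$ ensures that $\varphi(\sigma)\in H^\infty(\R^k)$ for $\sigma>0$. Hence
\[
\Big|\frac{\D}{\D\sigma}\|\varphi\|_{L^2}^2\Big|\le(p-1)\|Q\|_{L^\infty}^{p-1}\,\sigma^{-1}\|\varphi\|_{L^2}^2 .
\]
By homogeneity $\|\varphi(\sigma)\|^2_{L^2}=C\sigma^{\mu-\alpha+k/2}$ with $C>0$. It follows that $|\mu-\alpha+k/2|\le(p-1)\|Q\|^{p-1}_{L^\infty}$. So $\mathcal D(\mu)\neq0$ for all sufficiently negative $\mu$.

\emph{Step 5: resonances.} By Cramer's rule, \eqref{family} has a solution $\varrho^\mu\widehat W(\mu)$, where $\widehat W$ is meromorphic on $\C$ with values in $(\cH^0)^2$. Put
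\[
W:=j!\operatorname*{Res}_{\mu=\mu_0}\ (\mu-\mu_0)^{-j-1}\varrho^\mu\,\widehat W(\mu).
\]
Expanding $\varrho^\mu=\varrho^{\mu_0}\E^{(\mu-\mu_0)\log\varrho}$ shows that $W\in(\cA^{\mu_0})^2$. The residue is a contour integral and commutes with $\bL$, so $\bL W=(\log\varrho)^jH$.
\end{proof}

\subsection{Examples of resonances}\label{examples}

The symmetries of \eqref{U} produce resonant degrees. Phase invariance gives $\cL\,\I=0$, so $\mu=0$ is resonant. Invariance under time translation gives $\cL(\partial_\sigma U/U)=0$, so $\mu=-2$ is resonant. Both degrees occur in the first correction below, which is why we admit logarithms. Lemma \ref{solve} requires no information about other resonances or about the stability of $Q$.

\section{Formal construction of the approximate solution}\label{formal}

Fix an integer $n\ge2$ and set
\[
\tau(z):=|z|^{2n},\qquad\delta:=2-\frac2n\ge1 .
\]

\subsection{The two-scale ansatz}

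A function $u=\E^\Phi$ solves \eqref{nls} if and only if
\begin{equation}\label{E}
\cE(\Phi):=\I\partial_t\Phi+\Box\Phi+\nabla_x\Phi\cdot\nabla_x\Phi+\sum_{l=1}^m\epsilon_l(\partial_{z_l}\Phi)^2+\E^{(p-1)\re\Phi}
\end{equation}
vanishes. We look for $\Phi$ as a function of $(\sigma,x,z)$, evaluated at
\begin{equation}\label{sigma}
\sigma=\tau(z)-t,\qquad t\le0 .
\end{equation}
Then $\partial_t$ becomes $-\partial_\sigma$, and $\partial_{z_l}$ becomes $D_l:=\partial_{z_l}+(\partial_l\tau)\,\partial_\sigma$.

Give $z$ the weight $1/n$. For $a\in\R$, let $\cP^a$ be the space of finite sums of terms
\[
z^\gamma\,w(\sigma,x),\qquad\gamma\in\mathbb N_0^m,\quad w\in\cA^{a-|\gamma|/n}.
\]
These are modes with slowly varying polynomial amplitudes, and we call $a$ their \emph{weight}. Weights add under multiplication. The operator $\cL$ commutes with multiplication by $z^\gamma$, so it maps $\cP^a$ onto $\cP^{a-2}$ by Lemma \ref{solve}.

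Since $\partial_l\tau$ has weight $2-1/n$, we have $D_l\cP^a\subset\cP^{a-1/n}$. Thus two derivatives in $z$ lower the weight by $2/n=2-\delta$, whereas $\cL$ lowers it by $2$. The dispersion in $z$ is therefore of lower order, regardless of its sign. Our ansatz is
\begin{equation}\label{ansatz}
\Phi\sim\sum_{j\ge0}\Phi_j,\qquad\Phi_j\in\cP^{j\delta},\qquad\Phi_0=\log U .
\end{equation}

\subsection{The hierarchy}

We insert \eqref{ansatz} into \eqref{E} and collect terms of equal weight. The terms of weight $-2$ cancel by \eqref{U}. For $j\ge1$, the terms of weight $j\delta-2$ cancel if $\cL\Phi_j=-F_j$, where
\begin{equation}\label{Fj}
\begin{split}
F_j:={}&\sum_{l=1}^m\epsilon_l\Big(D_l^2\Phi_{j-1}+\sum_{\substack{a+b=j-1\\a,b\ge0}}D_l\Phi_a\,D_l\Phi_b\Big)+\sum_{\substack{a+b=j\\a,b\ge1}}\nabla_x\Phi_a\cdot\nabla_x\Phi_b\\
&+|U|^{p-1}\sum_{q=2}^j\frac{(p-1)^q}{q!}\sum_{\substack{a_1+\dots+a_q=j\\a_1,\dots,a_q\ge1}}\re\Phi_{a_1}\cdots\re\Phi_{a_q}.
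\end{split}
\end{equation}
The source $F_j$ involves only $\Phi_0,\dots,\Phi_{j-1}$ and belongs to $\cP^{j\delta-2}$. So we can choose $\Phi_j\in\cP^{j\delta}$ inductively for all $j$. For example,
\[
F_1=\sum_{l=1}^m\epsilon_l\Big(\partial_l^2\tau\,\frac{\partial_\sigma U}U+(\partial_l\tau)^2\,\frac{\partial^2_\sigma U}U\Big).
\]
Its two terms call for modes of degrees $0$ and $-2$, which are the resonant degrees of Section \ref{examples}.

From now on all functions are evaluated at \eqref{sigma}, so that
\[
\varrho^2=|t|+|x|^2+|z|^{2n}.
\]
We write $F=\cO(\varrho^a)$ if, for every multi-index $\nu$,
\[
|\partial_{t,X}^\nu F|\le C_\nu\,\varrho^{a-2|\nu|}\qquad\text{for }t\le0,\ 0<\varrho\le1 .
\]
Since $|z|\le\varrho^{1/n}$, and each derivative lowers the weight by at most $2$, every element of $\cP^a$ is $\cO(\varrho^{a-1/2})$. The loss of $1/2$ absorbs the logarithms.

\begin{lemma}\label{lemformal}
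For every $N\ge1$ we have $\cE(\Phi_0+\dots+\Phi_N)=\cO(\varrho^{N\delta-2})$.
\end{lemma}

\begin{proof}
We have $\Phi_1+\dots+\Phi_N=\cO(\varrho^{1/2})$ and $|U|^{p-1}=\cO(\varrho^{-2})$. Expand the exponential in \eqref{E} around $\Phi_0$ to so high an order that the remainder is $\cO(\varrho^{N\delta-2})$. What is left is a finite sum of terms of weights $j\delta-2$. Those with $j\le N$ cancel by construction. The others have weight at least $N\delta-1$.
\end{proof}

\section{Justification of the expansion}\label{just}

\subsection{Bounds for the approximate solution and its residual}

Fix an integer $K\ge d$ and write $\X=(1+|X|^2)^{1/2}$. We need a residual which is small on all of $\R^d$ as $t\uparrow0$, and not only near the singular point.

\begin{lemma}\label{lemapp}
There is a smooth function $\ua$ on $([-1,0]\times\R^d)\setminus\{(0,0)\}$ with the following properties.

{\rm(i)} $\ua/U(\tau(z)-t,x)\to1$ as $(t,X)\to(0,0)$, and $|\ua|\asymp\X^{-K}$ outside any neighbourhood of $(0,0)$.

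{\rm(ii)} For $-1\le t<0$ and all $\nu$,
\[
|\ua|\ge c\X^{-K},\qquad|\ua|^{p-1}\le C|t|^{-1},\qquad|\partial_X^\nu\ua|\le C_\nu|t|^{-|\nu|}|\ua| .
\]

{\rm(iii)} The residual $R:=\I\partial_t\ua+\Box\ua+f(\ua)$ satisfies, for all $\ell$ and $M$,
\[
\|\X^KR(t)\|_{H^\ell}\le C_{\ell,M}|t|^M .
\]
\end{lemma}

\begin{proof}
Let $\chi$ be smooth, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.

\emph{Step 1: summation at the singular point.} Since $\Phi_j=\cO(\varrho^{j\delta-1/2})$, we can choose $r_j\downarrow0$, $r_j\le1$, such that
\[
\big|\partial^\nu_{t,X}\big(\chi(\varrho/r_j)\Phi_j\big)\big|\le2^{-j}\varrho^{j\delta-1-2|\nu|}\qquad\text{for }|\nu|\le j .
\]
The sum $\Phi^\sharp:=\Phi_0+\sum_{j\ge1}\chi(\varrho/r_j)\Phi_j$ is locally finite for $\varrho>0$. For every $N$ it differs from $\Phi_0+\dots+\Phi_N$ by $\cO(\varrho^{N\delta})$. By Lemma \ref{lemformal}, $\cE(\Phi^\sharp)=\cO(\varrho^a)$ for every $a$. Put
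\[
\Phi^\flat:=\chi(\varrho)\Phi^\sharp-(1-\chi(\varrho))K\log\X .
\]
Then $\cE(\Phi^\flat)$ is smooth on $[-1,0]\times\R^d$ and vanishes to infinite order at $(0,0)$. For $|X|\ge2$ we have $\Phi^\flat=-K\log\X$.

\emph{Step 2: Taylor series at $t=0$.} We determine $\psi_1(X),\psi_2(X),\dots$ so that
\[
\cE\Big(\Phi^\flat+\sum_{j\ge1}t^j\psi_j\Big)=0
\]
as a formal power series in $t$, for $X\ne0$. The coefficient of $t^j$ is $\I(j+1)\psi_{j+1}$ plus an expression in $\Phi^\flat,\psi_1,\dots,\psi_j$. So the $\psi_j$ are defined recursively.

Each term of that expression contains, as a factor, a Taylor coefficient of $\cE(\Phi^\flat)$ or one of $\psi_1,\dots,\psi_j$, possibly differentiated. The remaining factors and their derivatives grow at most like powers of $|X|^{-1}$ as $X\to0$. By induction, every $\psi_j$ is smooth on $\R^d$ and vanishes to infinite order at $0$. Since $K(p-1)\ge2$, the same induction shows that $\psi_j$ is a symbol of order $-2j$, that is,
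\[
|\partial^\nu\psi_j|\le C_{j,\nu}\X^{-2j-|\nu|}.
\]

Let $\Psi_1:=\sum_{j\le d}t^j\psi_j$. For $j>d$ we have $\psi_j\in H^\infty$. Borel's lemma in this Fr\'echet space gives $\Psi_2\in C^\infty([-1,0];H^\infty)$ with Taylor series $\sum_{j>d}t^j\psi_j$. Define
\[
\Phi:=\Phi^\flat+\Psi_1+\Psi_2,\qquad\ua:=\E^\Phi .
\]
The function $\Psi_1+\Psi_2$ is smooth and vanishes to infinite order at $(0,0)$. Hence $\cE(\Phi)$ is smooth on $[-1,0]\times\R^d$. By construction it vanishes to infinite order on $t=0$.

For $|X|\ge2$, the $j$-th time derivative of $\cE(\Phi^\flat+\Psi_1)$ is a symbol of order $-2j-2$, uniformly in $t$, and it vanishes at $t=0$ if $j<d$. By Taylor's formula, $\cE(\Phi^\flat+\Psi_1)$ and all its time derivatives are symbols of order $-2d-2$ there. In this region, adding $\Psi_2$ changes $\cE$ by a smooth function of $t$ with values in $H^\infty$. Consequently $\cE(\Phi)\in C^\infty([-1,0];H^\infty)$, and
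\begin{equation}\label{flat}
\|\cE(\Phi)(t)\|_{H^\ell}\le C_{\ell,M}|t|^M\qquad\text{for all }\ell,M .
\end{equation}

\emph{Step 3: the bounds.} Near the origin $\Phi-\Phi_0=\cO(\varrho^{1/2})$. Away from it, $\Phi+K\log\X$ is bounded together with all its derivatives. This gives (i). Near the origin we also have $|\ua|\asymp\varrho^{-\alpha}$, and $|\partial_X^\nu\Phi|\le C_\nu\varrho^{-2|\nu|}$ for $\nu\neq0$. Since $\varrho^2\ge|t|$, we obtain (ii). Finally, $R=\ua\,\cE(\Phi)$, and each derivative of $\X^K\ua$ is bounded by a negative power of $|t|$. So \eqref{flat} implies (iii).
\end{proof}

\subsection{Stability and the main theorem}

For $-1\le t<0$ and integers $\ell\ge\ell_0:=K+d$, we use the scaled norms
\[
\cN_\ell(v)^2:=\sum_{a=0}^K\ \sum_{|\nu|\le\ell-a}|t|^{2|\nu|}\,\|\X^a\partial^\nu v\|_{L^2}^2 .
\]
The corresponding space $Y^\ell$ does not depend on $t$, and $\E^{\I t\Box}$ is a strongly continuous group on it. Sobolev's inequality and Lemma \ref{lemapp}(ii) give
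\begin{equation}\label{sob}
\|v/\ua(t)\|_{L^\infty}\le C|t|^{-d/2}\cN_{\ell_0}(v).
\end{equation}

\begin{lemma}\label{moser}
If $v\in Y^\ell$ and $|v|\le\frac12|\ua(t)|$, then
\[
\cN_\ell\big(f(\ua+v)-f(\ua)\big)\le C_\ell\,|t|^{-1}\cN_\ell(v).
\]
On this set the map $v\mapsto f(\ua+v)-f(\ua)$ is Lipschitz on bounded subsets of $Y^\ell$, locally uniformly in $t<0$.
\end{lemma}

\begin{proof}
Write $f(\ua+v)-f(\ua)=f(\ua)\,g(\zeta)$, where $\zeta=v/\ua$ and $g(\zeta)=f(1+\zeta)-1$. The function $g$ is smooth near $\{|\zeta|\le\frac12\}$, and $g(0)=0$.

Tile $\R^d$ by cubes of side $|t|$, and rescale each of them to the unit cube. On a cube with centre $X_0$ we have $\X\asymp\langle X_0\rangle$. By Lemma \ref{lemapp}(ii), the functions $\ua/\ua(X_0)$ and $f(\ua)/f(\ua(X_0))$ and their reciprocals are bounded in $C^\ell$, uniformly in the cube and in $t$. Moser's inequality on the unit cube gives $\|g(\zeta)\|_{H^j}\le C_j\|\zeta\|_{H^j}$. Hence, for $j\le\ell$,
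\[
\|f(\ua+v)-f(\ua)\|_{H^j}\le C_\ell\,|\ua(X_0)|^{p-1}\|v\|_{H^j}\le C_\ell'\,|t|^{-1}\|v\|_{H^j}
\]
on each rescaled cube. Multiply by $\langle X_0\rangle^a$, square, and sum over the cubes to obtain the first claim. The second follows in the same way from \eqref{sob} and the tame estimate
\[
\|g(\zeta_1)-g(\zeta_2)\|_{H^j}\le C_j\|\zeta_1-\zeta_2\|_{H^j}+C_j\|\zeta_1-\zeta_2\|_{L^\infty}\big(\|\zeta_1\|_{H^j}+\|\zeta_2\|_{H^j}\big).\qedhere
\]
\end{proof}

We can now state and prove the main result.

\begin{theorem}\label{th1}
Let $k,m\ge1$ and $\epsilon_1,\dots,\epsilon_m\in\{\pm1\}$. Let $p>1$ satisfy $0<s<1$, where $s=\frac k2-\frac2{p-1}$. Assume that there is a profile $Q$ on $\R^k$, and define $U$ by \eqref{U}.

Then, for all integers $n\ge2$ and $K\ge d$, there are $T>0$ and a solution $u\in C([-T,0);H^\infty(\R^d))$ of \eqref{nls} with the following properties.

{\rm(i)} $u$ extends smoothly to $([-T,0]\times\R^d)\setminus\{(0,0)\}$, and $|u|\le C\X^{-K}$ for $|X|\ge1$.

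{\rm(ii)} $u(t,x,z)/U(|z|^{2n}-t,x)\to1$ as $(t,x,z)\to(0,0,0)$.

{\rm(iii)} As $t\uparrow0$,
\[
\|u(t)\|_{L^\infty}\asymp|t|^{-\frac1{p-1}},\qquad\|\nabla_xu(t)\|_{L^2}^2\ge c\,|t|^{s-1+\frac m{2n}} .
\]
In particular, $\|u(t)\|_{H^1}\to\infty$ if $n>\frac m{2(1-s)}$.
\end{theorem}

\begin{proof}
The function $u=\ua+v$ solves \eqref{nls} if and only if
\begin{equation}\label{veq}
\I\partial_tv+\Box v=-\big(f(\ua+v)-f(\ua)\big)-R .
\end{equation}
Take $t_j\uparrow0$ and solve \eqref{veq} backwards in time from $v_j(t_j)=0$. By Lemma \ref{moser} there is a local solution in each $Y^\ell$. It can be continued as long as $\cN_\ell(v_j)$ stays bounded and $\|v_j/\ua\|_{L^\infty}$ stays away from $\frac12$.

We estimate $\cN_\ell(v_j)$ while $|v_j|\le\frac12|\ua|$. The operator $\Box$ is self-adjoint, so it contributes only through its commutator with the weight. For $1\le a\le K$ and $|\nu|\le\ell-a$,
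\[
|t|^{|\nu|}\big\|[\Box,\X^a]\partial^\nu v\big\|_{L^2}\le C|t|^{|\nu|}\big\|\X^{a-1}\big(|\nabla\partial^\nu v|+|\partial^\nu v|\big)\big\|_{L^2}\le C|t|^{-1}\cN_\ell(v).
\]
Differentiating the factors $|t|^{|\nu|}$ also costs at most $C_\ell|t|^{-1}\cN_\ell(v)$. Together with Lemma \ref{moser} this gives
\[
\Big|\frac{\D}{\D t}\cN_\ell(v_j)\Big|\le C_\ell\,|t|^{-1}\cN_\ell(v_j)+\cN_\ell(R).
\]
By Gronwall's lemma and Lemma \ref{lemapp}(iii), for $t\le t_j$ and every $M$,
\begin{equation}\label{gron}
\cN_\ell(v_j(t))\le\int_t^{t_j}\Big(\frac{|t|}{|t'|}\Big)^{C_\ell}\cN_\ell(R(t'))\,\D t'\le C_{\ell,M}|t|^M .
\end{equation}
The constants do not depend on $j$.

Use \eqref{gron} with $\ell=\ell_0$ and $M=d$, together with \eqref{sob}. It gives $\|v_j/\ua\|_{L^\infty}\le C|t|^{d/2}$, which is at most $\frac14$ for $|t|\le T$ if $T$ is small. By continuity, $v_j$ exists on $[-T,t_j]$, and \eqref{gron} holds there for all $\ell$ and $M$.

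For $j'>j$, the $L^2$ estimate for the difference of two solutions reads
\[
\|v_{j'}(t)-v_j(t)\|_{L^2}\le(|t|/|t_j|)^C\,\|v_{j'}(t_j)\|_{L^2}\le C_M|t_j|^{M-C},\qquad-T\le t\le t_j .
\]
Thus $(v_j)$ is a Cauchy sequence in $L^2$, locally uniformly on $[-T,0)$. By \eqref{gron} and interpolation it converges in every $H^\ell$. The limit $v$ solves \eqref{veq} and satisfies
\begin{equation}\label{vflat}
\|\X^Kv(t)\|_{H^\ell}\le C_{\ell,M}|t|^M\qquad\text{for all }\ell,M .
\end{equation}

Put $u=\ua+v$. Since $K>d/2$, we have $u\in C([-T,0);H^\infty)$. Moreover $\|v/\ua\|_{L^\infty}\to0$ as $t\uparrow0$. Lemma \ref{lemapp} and \eqref{vflat} now give (ii), the bound in (i), and the estimate of $\|u(t)\|_{L^\infty}$. Away from $(0,0)$ the function $u$ has no zeros and its spatial derivatives are locally bounded up to $t=0$. The equation then bounds all time derivatives as well, which completes (i).

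Finally, by (ii),
\[
|t|^{\beta/2}\,u\big(t,|t|^{1/2}y,|t|^{1/(2n)}\xi\big)\longrightarrow U(1+|\xi|^{2n},y)
\]
locally uniformly in $(y,\xi)\in\R^k\times\R^m$. The limit is not constant in $y$, because $Q\in L^{p+1}$ and $Q\not\equiv0$. By weak lower semicontinuity, the $L^2$ norm of the $y$-gradient of the left-hand side is bounded below for small $|t|$. Scaling back gives $\|\nabla_xu(t)\|^2_{L^2}\ge c|t|^{-\alpha-1+k/2+m/(2n)}$, as claimed.
\end{proof}

Solutions which are bounded in $L^2\cap L^\infty$ on compact time intervals are unique, by the $L^2$ estimate for differences. So $u$ is the solution of the Cauchy problem with datum $u(-T)\in H^\infty$, and its forward lifespan is exactly $T$.

\section{The equations covered}\label{cases}

Consider a general equation
\begin{equation}\label{gen}
\I\partial_tu+\sum_{j=1}^d\theta_j\,\partial_j^2u+\lambda|u|^{p-1}u=0\quad\text{on }\R^d,\qquad\theta_j,\lambda\in\{\pm1\}.
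\end{equation}
Call the $j$-th direction \emph{focusing} if $\theta_j=\lambda$. A non-elliptic equation has at least one focusing direction, for either sign of $\lambda$.

\begin{corollary}\label{cor}
In each of the following cases there is a datum in $H^\infty(\R^d)$, decaying like any prescribed power of $|X|^{-1}$, whose solution to \eqref{gen} blows up in finite time in $H^1$ and in $L^\infty$.

{\rm(a)} $d\ge2$, the equation is non-elliptic, and $5<p<5+\eta_1$.

{\rm(b)} $d\ge3$, at least two directions are focusing, and $3<p<3+\eta_2$. This includes \eqref{optics}.

{\rm(c)} $d\ge4$, at least three directions are focusing, and $p=3$.
\end{corollary}

\begin{proof}
Replacing $u$ by $\overline u$ changes the signs of $\lambda$ and of all $\theta_j$, so we may assume $\lambda=1$. Let $x$ consist of $k=1$, $2$ or $3$ focusing variables, respectively, and let $z$ consist of the others. In each case $0<s<1$, and Theorem \ref{known} provides a profile. Apply Theorem \ref{th1} with $n$ large.
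\end{proof}

\begin{remark}
The cubic equations on $\R^2$ and $\R^3$ remain open. For \eqref{optics} with $p=3$ the transverse equation is mass-critical, that is, $s=0$. Its stable blow-up then differs from the self-similar one by a double logarithm \cite{MR}, and our mode system does not describe it. We also make no claim about the stability of the solutions of Theorem \ref{th1}. They are constructed backwards from the singularity, so they are compatible with the pulse splitting observed for typical data.
\end{remark}

\appendix

\section{Regularity of the profiles}\label{app}

We prove Lemma \ref{lemU}. We regard $Q$ as a function of $r=|y|$.

\emph{Step 1: $Q$ has no zeros.} Let $M(r):=\int_0^r|Q|^2\rho^{k-1}\D\rho$. Multiply \eqref{profile} by $r^{k-1}\overline Q$, take imaginary parts and integrate. This gives
\begin{equation}\label{flux}
r^{k-1}\im(\overline QQ')+\tfrac14r^k|Q|^2=\tfrac s2M(r).
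\end{equation}
If $Q(r_0)=0$ for some $r_0>0$, then $M(r_0)=0$, and $Q\equiv0$ by uniqueness for the ordinary differential equation. Likewise $Q(0)=0$ would imply $Q\equiv0$. So $Q$ has no zeros, and it is smooth by elliptic regularity.

\emph{Step 2: decay.} For $r\ge1$ put $g:=r^\beta Q$. Then
\begin{equation}\label{geq}
g''+\Big(\frac{\I r}2+\frac\kappa r\Big)g'=-Vg,\qquad V:=\frac{\beta(\beta+2-k)}{r^2}+|Q|^{p-1},
\end{equation}
where $\kappa:=k-1-2\beta$, so that $\re\kappa=2s-1$. Since $Q\in L^{p+1}$, H\"older's inequality gives $\int_1^\infty|V|\,r^{-1}\D r<\infty$. The functions $Z:=g'/r$ and $\Gamma:=g-2\I Z$ satisfy
\[
Z'=-\Big(\frac{\I r}2+\frac{\kappa+1}r\Big)Z-\frac{Vg}r,\qquad\Gamma'=\frac{2\I}r\big((\kappa+1)Z+Vg\big).
\]
As $\re(\kappa+1)=2s>0$, for a large constant $A$ the quantity $N:=|\Gamma|+A|Z|$ obeys
\[
N'\le-\frac{|Z|}r+C\frac{|V|}rN .
\]
Hence $N$ is bounded and $|Z|/r$ is integrable. So $g$ is bounded and $\Gamma$ has a limit $c_\infty$. Since $|Q|^{p-1}=r^{-2}|g|^{p-1}$, it follows that $h:=Vg=O(r^{-2})$.

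By \eqref{geq}, $(r^\kappa\E^{\I r^2/4}g')'=-r^\kappa\E^{\I r^2/4}h$, which is integrable because $\re\kappa<1$. If $r^\kappa\E^{\I r^2/4}g'$ had a nonzero limit, then $r^{k-1}|Q'|^2\asymp r^{1-2s}$ for large $r$, contradicting $\nabla Q\in L^2$. Therefore
\begin{equation}\label{T}
g'=\cT h:=r^{-\kappa}\E^{-\I r^2/4}\int_r^\infty\rho^\kappa\E^{\I\rho^2/4}h(\rho)\,\D\rho=O(r^{-1}).
\end{equation}
In particular $Z\to0$ and $g\to c_\infty$.

\emph{Step 3: $c_\infty\ne0$.} By \eqref{T}, $Q'=O(r^{-\alpha-1})$. So \eqref{flux} gives $(r^{-2s}M)'=O(r^{-3})$, while $r^{-2s}M\to|c_\infty|^2/(2s)$. If $c_\infty=0$, then $M=O(r^{2s-2})\to0$. This is impossible, since $M$ is positive and increasing. Thus $|g|$ is bounded below on $[1,\infty)$.

\emph{Step 4: derivatives.} Let $S^a_j$ be the set of $h\in C^j([1,\infty))$ with $h^{(\nu)}=O(r^{a-\nu})$ for $\nu\le j$. We claim that $\cT S_j^a\subset S_j^{a+1}$ for all $a\le-2$. For $j=0$ this follows from the definition of $\cT$. For $j\ge1$, integration by parts gives
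\[
\cT h=\frac{2\I}rh+\cT h_1,\qquad h_1:=2\I r^{-\kappa}(r^{\kappa-1}h)'\in S_{j-1}^{a-2}.
\]
Consequently $(\cT h)'=-\frac\kappa r\cT h-\frac{\I r}2\cT h_1$, which lies in $S^a_{j-1}$ by induction. This proves the claim.

If $g\in S_j^0$, then $Vg\in S_j^{-2}$ by Step 3, and \eqref{T} gives $g\in S^0_{j+1}$. Hence $g\in S_j^0$ for all $j$.

For $x\neq0$ we have $U=|x|^{-\beta}g(|x|/\sqrt\sigma)$. So all $x$-derivatives of $U$ are bounded, and $|U|$ is bounded below, as $\sigma\downarrow0$, locally uniformly in $x\ne0$. Equation \eqref{U} then bounds all derivatives in $\sigma$. Thus $U$ extends smoothly to $\Omega$, with $U(0,x)=c_\infty|x|^{-\beta}\neq0$. \qed

\end{document}
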